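\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The dimension of $p$-harmonic measure]{Real Analyticity of the Dimension of $p$-Harmonic Measure on Snowflakes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-harmonic measure, von Koch snowflake, Hausdorff dimension, topological pressure, twisting}
\subjclass[2020]{Primary 35J92; Secondary 37F35, 28A80}

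\begin{abstract}
We study how the Hausdorff dimension $D(p)$ of $p$-harmonic measure on a planar fractal curve depends on $p$. We show that $D$ is real-analytic on $(1,\infty)$ for the von Koch snowflake and for every other self-conformal quasicircle. This answers the continuity question of J.~L.~Lewis. We also prove the exact formula $D(p)=1+\frac{2-p}{2}\tau(p)^2$, where $\tau(p)^2$ is the asymptotic variance of the twisting of the curve. Finally, we show that $D$ decreases on any given compact interval for von Koch snowflakes of small angle, that it is not monotone for some self-similar snowflakes, and that it can be discontinuous on a general quasicircle.
\end{abstract}
\maketitle

\section{Introduction}

A \textbf{$p$-harmonic function}, $1<p<\infty$, is a continuous weak solution of $\dv(|\nabla u|^{p-2}\nabla u)=0$. Suppose that $u$ is positive and $p$-harmonic near the boundary of a bounded plane domain $\Om$, and that it vanishes on $\partial\Om$. Its extension by zero has a Riesz measure $\mu_p$ on $\partial\Om$, called \textbf{$p$-harmonic measure}. When $p=2$ and $u$ is the Green function, this is harmonic measure.

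Harmonic measure has dimension one on snowflakes (Carleson \cite{C}; see also \cite{KW}) and on the boundary of every simply connected domain (Makarov \cite{Mak}). Its thermodynamic formalism on fractal Jordan curves was developed in \cite{PUZ}. The case $p\ne2$ was first studied by Bennewitz and Lewis \cite{BL}. They proved that on a quasicircle the dimension of $\mu_p$ is at least $1$ for $p<2$ and at most $1$ for $p>2$, with strict inequalities on the von Koch snowflake. The bounds were later extended and refined for simply connected domains (\cite{LNP,L2}), more general equations (\cite{Ak}) and higher dimensions (\cite{LNV,ALV}).

These results compare the dimension with a fixed integer, one exponent at a time. In the list of open problems in \cite{L1}, Lewis asks whether the dimension on the von Koch snowflake is a continuous or a decreasing function of $p$. He also asks whether it is always smaller than the dimension of the snowflake. As far as we know, continuity had not been proved at any $p\neq2$.

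In this paper we prove that the dimension is real-analytic in $p$ on every self-conformal quasicircle. We also express it exactly through the twisting of the curve. This formula contains the theorems of Carleson and of Bennewitz and Lewis on snowflakes, and it answers the last question affirmatively.

Analyticity theorems for dimensions go back to Ruelle \cite{Ru}. One extends a family of H\"older potentials to complex parameters and applies perturbation theory to the Perron--Frobenius operators; see \cite[Sections 5 and 7]{SU} for this step. There the potential comes from the derivative of the map. Here it comes from the solution of a degenerate nonlinear equation, whose rate of decay at the boundary changes with $p$, and the work lies in extending it. We perturb $\log u$ in a norm of Bloch type, where the linearized operator has a bounded right inverse. The two-constants theorem then carries exponential estimates from real to complex $p$. The exact formula comes from a family of conservation laws for the planar equation, which forces the pressure to vanish along a whole ellipse of potentials.

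The last section contains examples concerning monotonicity. It holds on compact intervals for von Koch snowflakes of small angle, and it fails for other self-similar snowflakes. We do not decide whether the dimension is decreasing on all of $(1,\infty)$ for the classical snowflake.

\section{Preliminaries and the main results}

This section fixes notation, recalls the estimates that we quote, and states the results.

Throughout, $\Om\subset\mathbb C$ is a bounded domain whose boundary $\Ga$ is a $K$-quasicircle. We put $d(z)=\dist(z,\Ga)$ and $\Om(\xi,r)=\Om\cap B(\xi,r)$, and we fix a point $z_0\in\Om$ where $d$ is largest. The metric $|dz|/d(z)$ is denoted by $k_\Om$. The letters $c,C,\kappa$ denote positive constants that may change, and $\asymp$ means that a ratio lies between two such constants.

We use the following geometry of quasidiscs \cite{GH}, with constants depending only on $K$. For $\xi\in\Ga$ and $r\le\diam\Om$ there is a point $a_r(\xi)\in\Om(\xi,r)$ with $d(a_r(\xi))\ge cr$. The hyperbolic geodesic joining $z$ and $z'$ has length at most $C|z-z'|$, and $k_\Om$-length at most $C\log(1+|z-z'|/\min\{d(z),d(z')\})$. On a geodesic ray from $z_0$, the part beyond a point $z$ has length at most $Cd(z)$. Every arc of $\Ga$ of diameter $r$ contains a set $\Ga\cap B(\xi,cr)$ with $\xi\in\Ga$.

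\begin{dfn}
A \textbf{positive solution} in $\Om\cap N$, where $N$ is open, is a positive $p$-harmonic function $u$ there that tends to $0$ on $\Ga\cap N$. Its measure $\mu_u$ is defined by
\[
\int\zeta\,d\mu_u=-\int_\Om|\nabla u|^{p-2}\nabla u\cdot\nabla\zeta\,dA,\qquad\zeta\in C_c^\infty(N).
\]
\end{dfn}

\begin{fact}[{\cite[Section 2]{BL}}]\label{BL}
There are $C,A\ge1$ and $\alpha\in(0,1]$, depending only on $p$ and $K$, with the following property. Let $u,v$ be positive solutions in $\Om(\xi,R)$, where $\xi\in\Ga$ and $R\le\diam\Om$. Let $r\le R/C$, $a=a_r(\xi)$ and $z\in\Om(\xi,r)$. Then
\begin{itemize}
\item[(a)] $C^{-1}(d(z)/r)^A\le u(z)/u(a)\le C(d(z)/r)^\alpha$;
\item[(b)] $\mu_u(B(\xi,r))\asymp r^{2-p}u(a)^{p-1}$;
\item[(c)] $u(z)/v(z)\asymp u(a)/v(a)$.
\end{itemize}
\end{fact}

Thus the measures of any two positive solutions defined near all of $\Ga$ are comparable. They are doubling, and so have no atoms. We write $\mu_p$ for any of them, and $\HD(\mu_p)$ for the infimum of the Hausdorff dimensions $\HD(E)$ of sets $E$ of full measure.

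The \textbf{capacitary function} of $\Om$ is the $p$-harmonic function in $\Om\setminus\overline B(z_0,d(z_0)/2)$ that equals $0$ on $\Ga$ and $1$ on the inner circle.

\begin{fact}[{\cite[Theorem 1.5]{LNP}}]\label{fund}
The capacitary function satisfies $|\nabla u|\asymp u/d$ on $\{d<d(z_0)/4\}$, with constants depending only on $p$.
\end{fact}

We also use the interior theory \cite{Man,IM}. A nonconstant $p$-harmonic function $v$ in the plane lies in $C^1\cap W^{2,2}_{\rm loc}$. Its critical points are isolated, and it is smooth away from them. If $v>0$ in $B(z,r)$, then $|\nabla\log v(z)|\le C/r$.

\begin{dfn}
An arc $I\subset\Ga$ is a \textbf{copy} of an arc $J\subset\Ga$ if $I=T(J)$, where $T$ is univalent on a neighborhood $N$ of $J$ and $T(N\cap\Om)=T(N)\cap\Om$. We call $T$ a copy map.

The curve $\Ga$ is \textbf{self-conformal} if there are a finite primitive directed graph, a closed arc $\Ga_i\subset\Ga$ for each vertex $i$, and a copy map $T_e$ of $\Ga_{t(e)}$ for each edge $e$ from $i(e)$ to $t(e)$, such that:
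\begin{itemize}
\item[(a)] $\Ga_i$ is the union of the arcs $T_e(\Ga_{t(e)})$ with $i(e)=i$, and these meet only at endpoints;
\item[(b)] $|T_e'|<1$ on $\Ga_{t(e)}$;
\item[(c)] countably many copies of the arcs $\Ga_i$ cover $\Ga$ up to a countable set.
\end{itemize}
\end{dfn}

\begin{dfn}
Let $0<\theta\le\pi/3$. To \textbf{bend} an oriented segment is to replace it by a chain of four equal segments that have angles $0,-\theta,\theta,0$ relative to it. The \textbf{von Koch snowflake of angle $\theta$} is obtained from a positively oriented equilateral triangle by bending all segments repeatedly. The classical snowflake has $\theta=\pi/3$.
\end{dfn}

These snowflakes are self-conformal (Section \ref{ex}). So are the Julia sets of $z^2+c$ with $c$ inside the main cardioid: take inverse branches of a high iterate.

\begin{dfn}
For $\xi\in\Ga$, let $\arg_\xi$ be the continuous branch of $z\mapsto\arg(z-\xi)$ on $\Om$ whose value at $z_0$ lies in $[0,2\pi)$. The \textbf{twisting} of $\Ga$ at $\xi$ and scale $r$ is $\arg_\xi a_r(\xi)$. Another choice of $a_r(\xi)$ changes it by a bounded amount.
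\end{dfn}

Our main results are the following.

\begin{thm}[Theorem A]
Let $\Ga$ be self-conformal. For every $p\in(1,\infty)$ there is a number $D(p)$ such that
\[
\lim_{r\to0}\frac{\log\mu_p(B(\xi,r))}{\log r}=D(p)\qquad\text{for $\mu_p$-a.e. }\xi .
\]
In particular $\HD(\mu_p)=D(p)$. The function $D$ is real-analytic on $(1,\infty)$.
\end{thm}

\begin{thm}[Theorem B]
Let $\Ga$ be self-conformal. The quantity
\[
\tau(p)=\limsup_{r\to0}\frac{|\arg_\xi a_r(\xi)|}{\sqrt{2\log(1/r)\,\log\log\log(1/r)}}
\]
is $\mu_p$-a.e.\ constant, and
\begin{equation}\label{formula}
D(p)=1+\frac{2-p}{2}\,\tau(p)^2 .
\end{equation}
If $\HD(\Ga)>1$, then $\tau(p)>0$ and $D(p)<\HD(\Ga)$ for every $p$. In that case also $D'(2)<0$, and $\mu_p\perp\mu_q$ for $p\neq q$.
\end{thm}

\begin{thm}[Theorem C]\
\begin{itemize}
\item[(a)] Let $D_\theta$ be the dimension function of the von Koch snowflake of angle $\theta$. As $\theta\to0$, we have $\theta^{-2}D_\theta'(p)\to-1/(4\log4)$ uniformly on compact subsets of $(1,\infty)$.
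\item[(b)] If $1<p_1<p_2<2$ or $2<p_1<p_2$, there is a self-similar snowflake, self-conformal in the above sense, with $D(p_1)<D(p_2)$.
\item[(c)] For every $p_0>2$ there is a quasicircle for which $p\mapsto\HD(\mu_p)$ is discontinuous at $p_0$.
\end{itemize}
\end{thm}

\begin{rem}
For the classical snowflake, Theorems A and B show that $D$ is strictly decreasing near $2$ and has finitely many critical points in each compact interval. By Theorem C(b), self-similarity alone does not exclude such points. By Theorem C(c), some hypothesis like self-conformality is needed for continuity.
\end{rem}

Theorems A, B and C are proved in Sections \ref{real}, \ref{twist} and \ref{ex}.

\section{Quotients of solutions near the boundary}\label{quot}

Here we prove a decay estimate that applies both to quotients of solutions and to the linearized equation. H\"older continuity of quotients in Lipschitz domains is due to Lewis and Nystr\"om \cite{LN}. Our proof uses a barrier and the interior Harnack inequality, in the spirit of \cite{DS}.

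Put $a_p(x)=I+(p-2)xx^T/(x\cdot x)$ and
\[
N_p(w)=a_p(\nabla w):\nabla^2w+(p-1)\nabla w\cdot\nabla w .
\]
If $w$ is real and $\nabla w\neq0$, then $e^w$ is $p$-harmonic exactly when $N_p(w)=0$. For a function $h$ with $h'>0$,
\begin{equation}\label{chain}
N_p(h(w))=h'N_p(w)+(p-1)(h''+h'^2-h')|\nabla w|^2 .
\end{equation}

\begin{dfn}
A function $w$ is \textbf{$M$-regular} in $\Om\cap N$ if $e^w$ is a positive solution there, $M^{-1}\le d|\nabla w|\le M$, and $d^2|\nabla^2w|\le M$.
\end{dfn}

By Fact \ref{fund} and interior estimates, the logarithm of the capacitary function is regular on $\{d<d(z_0)/4\}$. It also satisfies $d^3|\nabla^3w|\le C$ there.

For a regular $w$, let $L=a_0:\nabla^2+b_0\cdot\nabla$ be the linearization of $N_p$ at $w$. The matrix $a_0=a_p(\nabla w)$ is uniformly elliptic, and $|b_0|\le C/d$. Linearizing \eqref{chain} gives, for every $C^2$ function $h$,
\begin{equation}\label{Lh}
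L(h(w))=(p-1)(h''+h')|\nabla w|^2 .
\end{equation}

\begin{lem}\label{osc}
Let $w$ be $M$-regular in $\Om(\xi,R)$, where $R\le\diam\Om$. Let $\psi\in C^1\cap W^{2,2}_{\rm loc}(\Om(\xi,R))$ be real, with oscillation at most $M$. Suppose that $\psi$ is $C^2$ off a discrete set $Z$, and that $|\nabla\psi|\ge|\nabla w|$ on $Z$. Suppose also that there are measurable $a,b$ with $M^{-1}I\le a\le MI$ such that, off $Z$,
\[
|a:\nabla^2\psi+b\cdot\nabla\psi|\le\frac{M}{Rd},\qquad
|a-a_0|+d|b-b_0|\le M\min\{1,d|\nabla\psi|\}.
\]
Then $\osc_{\Om(\xi,r)}\psi\le C(r/R)^\kappa$ for $r<R$, where $C$ and $\kappa$ depend only on $p,K,M$.
\end{lem}

\begin{proof}
Choose $\rho=\rho(K)$ so that geodesics between points of $\Om(\xi,2\rho r)$ stay in $\Om(\xi,r/2)$. It suffices to prove that for $r\le R/C$,
\begin{equation}\label{step}
\osc_{\Om(\xi,\rho r/2)}\psi\le(1-c)\osc_{\Om(\xi,r)}\psi+C\,r/R .
\end{equation}
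Put $F=r/R$ and rescale so that $r=1$. Let $m$ be the oscillation of $\psi$ on $\Om(\xi,1)$. We may assume that $m>C_1F$, where the large constant $C_1$ is chosen last. Replacing $\psi$ by $\pm\psi+{\rm const}$, we may assume that $0\le\psi\le m$ there and that $\psi(a_\rho(\xi))\ge m/2$.

Normalize $u=e^w$ to have supremum $1$ on $\Om(\xi,1)$. With $\e=1/(2A)$, Fact \ref{BL}(a) gives $u^\e\ge c\sqrt d$. Put
\[
\chi=1-2|z-\xi|^2/\rho^2+u^\e .
\]
The quadratic term contributes $O(d)$ to $d^2L\chi$. So by \eqref{Lh} there is $\delta>0$ such that on $V=\Om(\xi,\rho)\cap\{d<\delta\}$,
\[
d^2L\chi\ge cu^\e,\qquad d|\nabla\chi|+d^2|\nabla^2\chi|\le Cu^\e .
\]
Apply the Krylov--Safonov Harnack inequality \cite[Theorems 9.20 and 9.22]{GT} along a chain of boundedly many discs. If $C_1$ is large, it gives $\psi\ge c_2m$ at all points of $\Om$ with $|z-\xi|\le\rho$ and $d\ge\delta$.

Let $c_3\le c_2/2$ and $t>0$ be small, and put $\Phi=c_3m\chi+tw$. Then $\Phi\le\psi$ on $\partial V\cap\Om$, and $\Phi\to-\infty$ at $\Ga$. If $\psi-\Phi$ is negative somewhere in $V$, it therefore has a minimum in $V$. At that point put $y=c_3mu^\e+t$. By \eqref{Lh} we have $d^2L\Phi\ge cy$, while $d|\nabla\Phi|+d^2|\nabla^2\Phi|\le Cy$. Since $\nabla\psi=\nabla\Phi$ and $y$ is small, the point is not in $Z$. Hence $\nabla^2\psi\ge\nabla^2\Phi$ there, and
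\[
MFd\ \ge\ d^2(a:\nabla^2\Phi+b\cdot\nabla\Phi)\ \ge\ cy-Cy^2\ \ge\ c'c_3m\sqrt d .
\]
This is impossible if $C_1$ is large. Letting $t\to0$, we get $\psi\ge c_3m\chi$ on $V$. Thus $\psi\ge c_3m/2$ on $\Om(\xi,\rho/2)$, which proves \eqref{step}.
\end{proof}

\begin{lem}\label{ratio}
Let $w$ be $M$-regular in $\Om(\xi,R)$. Suppose that either
\begin{itemize}
\item[(a)] $e^{\tilde w}$ is a positive solution in $\Om(\xi,R)$, or
\item[(b)] $\tilde w=w_1\circ T$, where $T$ is a copy map defined near $\overline B(\xi,R)$, and $w_1$ is $M$-regular in $\Om$ near $T(\overline B(\xi,R))$ for the same $p$.
\end{itemize}
Then $\osc_{\Om(\xi,r)}(\tilde w-w)\le C(r/R)^\kappa$ for $r\le R/C$. The constants depend only on $p,K,M$ and, in case {\rm(b)}, on $R$ and $T$.
\end{lem}

\begin{proof}
We first show that $\psi=\tilde w-w$ has bounded oscillation on $\Om(\xi,R/C)$. In case (a) this is Fact \ref{BL}(c).

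In case (b) the chain rule gives $d|\nabla\tilde w|\asymp1$ and $|N_p(\tilde w)|\le C/d$. Normalize $\tilde w$ by an additive constant so that $c\,d^A\le e^{\tilde w}\le Cd^\alpha$ near $\xi$. Let $h_\pm(t)=t\pm e^{t/(2A)}$. By \eqref{chain}, in a smaller set $\Om(\xi,R')$,
\[
\pm d^2N_p(h_\pm(\tilde w))\ge c\sqrt d-Cd>0 .
\]
So $e^{h_+(\tilde w)}$ is a subsolution and $e^{h_-(\tilde w)}$ is a supersolution, and both are comparable to $e^{\tilde w}$. By the comparison principle, the $p$-harmonic function in $\Om(\xi,R')$ with boundary values $e^{\tilde w}$ is comparable to $e^{\tilde w}$. Fact \ref{BL}(c) applies to this function and gives the bound.

Now let $Z$ be the critical set of $\tilde w$, and put $G(x)=a_p(x):\nabla^2w+(p-1)|x|^2$. Off $Z$,
\[
N_p(\tilde w)=a_p(\nabla\tilde w):\nabla^2\psi+b_0\cdot\nabla\psi+E,
\qquad E=G(\nabla\tilde w)-G(\nabla w)-b_0\cdot\nabla\psi .
\]
We have $|E|\le C|\nabla\psi|^2$ and $|a_p(\nabla\tilde w)-a_0|\le Cd|\nabla\psi|$. This follows from Taylor's formula when $|\nabla\psi|\le|\nabla w|/2$, and from the boundedness of $a_p$ otherwise. Also $d|\nabla\psi|\le C$. So Lemma \ref{osc} applies with $a=a_p(\nabla\tilde w)$ and $b=b_0+E\nabla\psi/|\nabla\psi|^2$, where $b=b_0$ if $\nabla\psi=0$.
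\end{proof}

\section{Analytic extensions of solutions}\label{ext}

In this section we construct solutions near $\Ga$ that depend holomorphically on $p$. No self-similarity is used.

Fix $p_0\in(1,\infty)$ and assume that $\diam\Om=1$. Let $w$ be the logarithm of the capacitary function for $p_0$, plus a constant chosen so that $\{w\le0\}\subset\{d<d(z_0)/4\}$. Let $L$ be the linearization at $w$, and put $U=\{w<-1\}$. All constants in this section depend only on $p_0$ and $K$.

Let $Y$ be the Banach algebra of complex functions on $U$ with finite norm
\[
\|f\|=\sup|f|+\sup_{z\ne z'}\min\{d(z),d(z')\}^{1/2}\,\frac{|f(z)-f(z')|}{|z-z'|^{1/2}} .
\]
Let $X$ be the space of $C^2$ functions on $U$ for which the seminorm $\|\psi\|_X=\|d\nabla\psi\|+\|d^2\nabla^2\psi\|$ is finite. Then $w\in X$.

\begin{lem}\label{inverse}
There is a bounded linear map $\mathcal R:Y\to X$ such that $d^2L(\mathcal Rf)=f$ on $\{w<-3\}$. It commutes with complex conjugation, and $f\mapsto\mathcal Rf(z)$ is continuous for each $z\in U$.
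\end{lem}

\begin{proof}
Let $\|f\|\le1$. Choose a smooth $\zeta$ supported in $(-1,1)$ with $\sum_{j\in\mathbb Z}\zeta(t+j)=1$, and put $f_j=\zeta(w+j)f$ for $j\ge3$. For $n>j+1$, solve $d^2L\psi_{j,n}=f_j$ with zero boundary values in the smoothly bounded set $\{-n<w<0\}$.

The function $h(t)=1/(1+e^t)$ satisfies $h''+h'=-2e^t/(1+e^t)^3$. By \eqref{Lh} and the maximum principle, $|\psi_{j,n}|\le Ch(w+j)$. Since $Le^{-w}=0$, we also get $|\psi_{j,n}-\psi_{j,n'}|\le Ce^{-n-w}$ for $n'>n$. So $\psi_{j,n}$ converges to a function $\psi_j$, which is linear in $f$ and satisfies
\begin{equation}\label{psij}
d^2L\psi_j=f_j,\qquad|\psi_j|\le C\min\{1,e^{-(w+j)}\}.
\end{equation}

Let $z\in U$ and $B_z=B(z,c\,d(z))$, with $c$ so small that $w$ varies by less than $1/2$ on $B_z$. We claim that
\begin{equation}\label{oscj}
\osc_{B_z}\psi_j\le Ce^{-\kappa|w(z)+j|}.
\end{equation}
If $w(z)+j\ge-C$, this follows from \eqref{psij}. Otherwise let $\xi\in\Ga$ be a point nearest to $z$, and put $R=c_1d(z)e^{|w(z)+j|/A}$ with $c_1$ small. As $w(z)\ge A\log d(z)-C$, we have $R\le Cc_1$. By Fact \ref{BL}(a), on $\Om(\xi,R)$,
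\[
w\le w(z)+A\log(R/d(z))+C<-j-1 .
\]
Thus $L\psi_j=0$ there. Lemma \ref{osc}, applied to the real and imaginary parts of $\psi_j$, gives \eqref{oscj}.

The function $f_j$ vanishes on $B_z$ unless $|w(z)+j|\le2$. So the interior Schauder estimates bound the scaled $C^{2,1/2}$ norm of $\psi_j-\psi_j(z)$ on $\frac12B_z$ by $Ce^{-\kappa|w(z)+j|}$. The sum of these bounds over $j$ is bounded independently of $z$. Together with \eqref{psij}, this shows that $\mathcal Rf=\sum_{j\ge3}\psi_j$ has the stated properties.
\end{proof}

\begin{prop}\label{family}
There are a disc $\Delta\subset\mathbb C$ centered at $p_0$ and functions $w_p\in X$, $p\in\Delta$, such that:
\begin{itemize}
\item[(a)] $w_{p_0}=w$, and $p\mapsto w_p(z)$ is holomorphic for each $z\in U$;
\item[(b)] $\|w_p\|_X\le C$ and $|\nabla w_p-\nabla w|\le|\nabla w|/2$;
\item[(c)] for real $p$, the function $w_p$ is real and is $C$-regular in $\{w<-3\}$ for the exponent $p$.
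\end{itemize}
\end{prop}

\begin{proof}
Put $Q(p,\psi)=d^2(N_p(w+\psi)-L\psi)$, with the dot product extended bilinearly. For small $\|\psi\|_X$, the function $d^2\,\nabla(w+\psi)\cdot\nabla(w+\psi)$ is invertible in $Y$. So $Q$ is a bounded holomorphic $Y$-valued function of $(p,d\nabla\psi,d^2\nabla^2\psi)$ near $(p_0,0,0)$. Moreover $Q(p_0,0)=0$ and $\partial_\psi Q(p_0,0)=0$.

By the Implicit Function Theorem, the equation $f+Q(p,\mathcal Rf)=0$ has a unique small solution $f_p\in Y$ for $p$ near $p_0$. It is holomorphic in $p$. By uniqueness, $f_{p_0}=0$ and $f_p$ is real for real $p$. Put $w_p=w+\mathcal Rf_p$. On $\{w<-3\}$,
\[
d^2N_p(w_p)=Q(p,\mathcal Rf_p)+f_p=0 .
\]
Integrating along geodesics near $\Ga$ gives $|w_p-w|\le C\|f_p\|\log(1/d)+O(1)$, whereas $w\le\alpha\log d+C$. So if $\Delta$ is small, then $e^{w_p}\to0$ at $\Ga$, and (b) and (c) hold.
\end{proof}

\section{Real analyticity of the dimension}\label{real}

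We now turn the functions $w_p$ into a holomorphic family of H\"older potentials and prove Theorem A. In this section and the next, $\Ga$ is self-conformal.

Let $\Sigma$ be the space of infinite paths $\om=\om_1\om_2\cdots$ in the graph, and let $\sigma$ be the shift. For a finite path $\om$ of length $n$, ending at the vertex $t(\om)$, put
\[
T_\om=T_{\om_1}\circ\cdots\circ T_{\om_n},\qquad\Ga_\om=T_\om(\Ga_{t(\om)}),\qquad r_\om=\diam\Ga_\om .
\]
For $\om\in\Sigma$, let $\pi(\om)$ be the point common to the arcs $\Ga_{\om|n}$. Let $H_\beta$ be the Banach space of functions on $\Sigma$ whose oscillation on cylinders of length $n$ is $O(\beta^n)$. We write $S_n$ for Birkhoff sums and $P$ for the topological pressure.

\begin{fact}[\cite{PP,PU}]\label{thermo}
The pressure is real-analytic on the real functions in $H_\beta$. Each such $\Phi$ has a unique equilibrium state $m$. It is ergodic, and $m[\om|n]\asymp\exp(S_n\Phi(\om)-nP(\Phi))$. Two such potentials with the same equilibrium state are cohomologous up to a constant.

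For real $\Psi\in H_\beta$, the first two derivatives of $t\mapsto P(\Phi+t\Psi)$ at $0$ are the mean and the asymptotic variance of $\Psi$ under $m$. The variance vanishes exactly when $\Psi$ is cohomologous to a constant, and $S_n\Psi$ obeys the law of the iterated logarithm.
\end{fact}

The potential $g(\om)=\log|T'_{\om_1}(\pi\sigma\om)|$ is negative and H\"older continuous. For small $r_0$, each $T_e$ contracts the $r_0$-neighborhood of $\Ga_{t(e)}$ into that of $\Ga_{i(e)}$. Choose points $z_i\in\Om$ at a distance from $\Ga_i$ much smaller than $r_0$, and put $z_\om=T_\om(z_{t(\om)})$. By Koebe's theorem,
\[
d(z_{\om|n})\asymp|z_{\om|n}-\pi\om|\asymp r_{\om|n}\asymp e^{S_ng(\om)}.
\]
For each edge $e$, join $z_{i(e)}$ to $z_e$ by a curve in $\Om$ close to $\Ga_{i(e)}$. Its image under $T_\om$ joins $z_\om$ to $z_{\om e}$ and has bounded $k_\Om$-length. If the points $z_i$ are close enough to $\Ga_i$, all these curves lie in $\{w<-3\}$.

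\begin{prop}\label{pot}
After shrinking $\Delta$, there are $\beta<1$ and a bounded holomorphic map $\Delta\ni p\mapsto\phi_p\in H_\beta$, real for real $p$, such that
\[
S_n\phi_p(\om)=w_p(z_{\om|n})+O(1)\qquad\text{uniformly in $n$ and $\om$}.
\]
\end{prop}

\begin{proof}
Put $\phi_{p,n}(\om)=w_p(z_{\om_1\cdots\om_n})-w_p(z_{\om_2\cdots\om_n})$. For $n=1$ the second point is $z_{t(\om_1)}$. Let $\delta_n(p,\om)=\phi_{p,n+1}(\om)-\phi_{p,n}(\om)$. This is holomorphic in $p$. It is the difference of two increments of $w_p$ along curves of bounded $k_\Om$-length, so $|\delta_n|\le C$ on $\Delta$.

Now let $p$ be real, and put $\psi=w_p\circ T_{\om_1}-w_p$. Then
\[
\delta_n(p,\om)=\psi(z_{\om_2\cdots\om_{n+1}})-\psi(z_{\om_2\cdots\om_n}),
\]
and both points are exponentially close to $\pi\sigma\om$. By Lemma \ref{ratio}, $\delta_n(p,\om)$ tends to $0$ exponentially, uniformly in $\om$. Hence the closed sets
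\[
E_j=\{p\in\Delta\cap\mathbb R:\ |\delta_n(p,\om)|\le j(1-1/j)^n\text{ for all }n,\om\}
\]
cover $\Delta\cap\mathbb R$. By Baire's theorem, one of them contains a compact interval $J$ of positive length.

The harmonic measure of $J$ in $\Delta\setminus J$ is bounded below on the concentric disc $\frac12\Delta$. So the two-constants theorem gives $\lambda<1$ such that
\[
|\delta_n(p,\om)|\le C\lambda^n\qquad\text{for all }p\in\tfrac12\Delta,\ n\ge1,\ \om\in\Sigma .
\]
The function $\delta_n$ depends only on $n+1$ symbols. Thus for $\lambda<\beta<1$ its norm in $H_\beta$ is $O((\lambda/\beta)^n)$, and $\phi_p=\phi_{p,1}+\sum_n\delta_n(p,\cdot)$ is holomorphic with values in $H_\beta$. Finally,
\[
S_n\phi_p(\om)=\sum_{k=0}^{n-1}\phi_{p,n-k}(\sigma^k\om)+O(1),
\]
and this sum telescopes to $w_p(z_{\om|n})-w_p(z_{t(\om_n)})$.
\end{proof}

Increasing $\beta$, we may assume that $g\in H_\beta$. Put
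\[
\eta_p=\phi_p-g,\qquad\Phi_p=g+(p-1)\eta_p ,
\]
and for real $p$ let $m_p$ be the equilibrium state of $\Phi_p$.

\begin{proof}[Proof of Theorem A]
Let $p\in\Delta$ be real, and let $\mu_p$ be the measure of $e^{w_p}$. By Fact \ref{BL}(b) and Proposition \ref{pot},
\[
\mu_p(B(\pi\om,r_{\om|n}))\asymp\mu_p(\Ga_{\om|n})\asymp r_{\om|n}^{2-p}\,e^{(p-1)w_p(z_{\om|n})}\asymp e^{S_n\Phi_p(\om)}.
\]
Summing over all paths of length $n$ gives $P(\Phi_p)=0$. Hence $\mu_p|_{\Ga_i}$ is comparable to the image under $\pi$ of the restriction of $m_p$ to the paths starting at $i$. By the ergodic theorem, at almost every point of $\Ga_i$ the local dimension of $\mu_p$ is
\begin{equation}\label{dim}
D(p)=\frac{\int\Phi_p\,dm_p}{\int g\,dm_p}.
\end{equation}

Let $T$ be a copy map of $\Ga_i$. Lemma \ref{ratio}(b) and Fact \ref{BL}(b) give $\mu_p(B(T\xi,r))\asymp\mu_p(B(\xi,r))$ for $\xi\in\Ga_i$. So $T$ preserves null sets and local dimensions. As $\mu_p$ has no atoms, the local dimension is $D(p)$ almost everywhere on $\Ga$.

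The numerator and denominator in \eqref{dim} are the derivatives at $t=0$ of $P(\Phi_p+t\Phi_p)$ and $P(\Phi_p+tg)$. By Fact \ref{thermo} and Proposition \ref{pot}, both are real-analytic in $p$, and the denominator is negative. Since $p_0$ was arbitrary, the theorem follows.
\end{proof}

\section{Conservation laws and twisting}\label{twist}

This section contains the proof of Theorem B. We first show that the direction of the gradient follows the twisting of the curve.

Let $F$ map $\Om$ conformally onto the unit disc, with $F(z_0)=0$. A \textbf{slit collar} is the preimage under $F$ of a thin annulus $\{1-\delta<|z|<1\}$ with one radius removed. If $w$ is regular near all of $\Ga$, then $\arg\nabla w$ has a continuous branch $\Theta$ on a slit collar.

\begin{lem}\label{angle}
For each $C_0$, the difference $\Theta(z)-\arg_\xi z$ is bounded over all $\xi\in\Ga$ and all $z$ in a thin slit collar with $|z-\xi|\le C_0d(z)$.
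\end{lem}

\begin{proof}
If the gradients of two regular functions make an angle less than $\pi/2$ near $\Ga$, then their branches $\Theta$ differ by a bounded amount. This applies to any two regular functions $w,\tilde w$ with the same exponent. Indeed, Lemma \ref{ratio}(a) and interpolation with the bound on second derivatives give $d|\nabla(\tilde w-w)|\to0$ at $\Ga$. It also applies to $w_p$ and $w_{p_0}$, by Proposition \ref{family}(b). As $(1,\infty)$ is connected, it suffices to treat $p=2$ and $e^w=-\log|F|$. In this case $\Theta=\pi-\arg F'+\arg F$.

We use the secant map from Hopf's proof of the Umlaufsatz. Let $\gamma(s)=F^{-1}(sF(\xi))$ for $0\le s\le1$. Let $H(s,t)$ be the continuous branch of $\arg(\gamma(s)-\gamma(t))$, $s<t$, with $H(s,1)=\arg_\xi\gamma(s)$. It extends continuously to $s=t<1$ as a branch of $\arg(-\gamma'(s))$.

Fix $s$ and let $t$ run from $s$ to $1$. On the first piece of hyperbolic length one, $H(s,t)$ changes by $O(1)$, by Koebe's theorem. The rest of $\gamma$ has length at most $Cd(\gamma(s))$ and lies at distance at least $c\,d(\gamma(s))$ from $\gamma(s)$. Therefore $H(s,s)=\arg_\xi\gamma(s)+O(1)$. In particular $H(0,0)=O(1)$, and so $H(s,s)=-\arg F'(\gamma(s))+O(1)$. Every point $z$ in the statement lies within bounded $k_\Om$-distance of $\gamma$. Since $\arg F'$ and $\arg_\xi$ are Lipschitz for $k_\Om$, the lemma follows.
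\end{proof}

On each $\Ga_i\times\Om$ choose a branch of $\arg(z-\xi)$ that is continuous in $(\xi,z)$. It differs from $\arg_\xi z$ by a bounded amount. For $\xi\in\Ga_{t(e)}$ and $z\in\Om$ near $\Ga_{t(e)}$, these choices determine a branch of
\[
\arg\frac{T_ez-T_e\xi}{z-\xi}=\arg(T_ez-T_e\xi)-\arg(z-\xi).
\]
The quotient is holomorphic and nonzero for $z,\xi$ in a simply connected neighborhood of the arc, so this branch extends to a Lipschitz function. Let $\varrho(\om)$ be its value for $e=\om_1$ and $z=\xi=\pi\sigma\om$. The potential $\varrho$ does not depend on $p$, and we may assume that it lies in $H_\beta$. Telescoping gives
\begin{equation}\label{rho}
S_n\varrho(\om)=\arg_{\pi\om}z_{\om|n}+O(1).
\end{equation}

The following vector fields correspond to the solutions with separated variables in the hodograph plane (cf.\ \cite{Ar,IM}). The limiting case $(s,t)=(1,0)$ is related to the identities for level lines in \cite{Al}.

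\begin{lem}\label{law}
Let $u$ be $p$-harmonic with $\nabla u=|\nabla u|e^{i\Theta}\ne0$. Put $\nu=e^{i\Theta}$ and $\nu^\perp=i\nu$. For $c\in\mathbb R$ let
\[
s(c)=\frac{(p-1)(1+c^2)}{1+(p-1)c^2},\qquad t(c)=\frac{(p-2)c}{1+(p-1)c^2},\qquad G_c=|\nabla u|^{s(c)}e^{t(c)\Theta}.
\]
Then the field $V_c=G_c(\nu-c\nu^\perp)$ has divergence zero.
\end{lem}

\begin{proof}
Put $\ell=\log|\nabla u|$, and let $\partial_\nu,\partial_\perp$ be the derivatives along $\nu,\nu^\perp$. We have $\dv\nu=\partial_\perp\Theta$ and $\dv\nu^\perp=-\partial_\nu\Theta$. The equations $\operatorname{curl}\nabla u=0$ and $\dv(|\nabla u|^{p-1}\nu)=0$ become
\[
\partial_\perp\ell=\partial_\nu\Theta,\qquad\partial_\perp\Theta=-(p-1)\partial_\nu\ell .
\]
Hence
\[
G_c^{-1}\dv V_c=\bigl(s-(p-1)+(p-1)ct\bigr)\partial_\nu\ell+\bigl(t-c(s-1)\bigr)\partial_\nu\Theta .
\]
Both coefficients vanish for $s=s(c)$ and $t=t(c)$.
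\end{proof}

\begin{prop}\label{ellipse}
For real $p\in\Delta$ and all $c\in\mathbb R$,
\[
P\bigl(g+s(c)\eta_p+t(c)\varrho\bigr)=0 .
\]
\end{prop}

\begin{proof}
By analyticity it suffices to treat small $c$. Let $u=e^{w_p}$. Let $B$ be a small disc centered at an interior point of the arc $\Ga_1$, with $\Om\cap B$ inside a slit collar.

For real numbers $b,s,t,\e$, put
\[
\Psi=bg+s\eta_p+t\varrho+\e\phi_p,\qquad H=d^{\,b-2}|\nabla u|^se^{t\Theta}u^\e .
\]
We have $|\nabla u|\asymp u/d$. So Proposition \ref{pot}, Lemma \ref{angle} and \eqref{rho} give $H\asymp r_{\om|n}^{-2}e^{S_n\Psi(\om)}$ within bounded $k_\Om$-distance of $z_{\om|n}$. Every point of $\Om\cap B$ is within bounded $k_\Om$-distance of some $z_\om$. The discs $B(z_\om,d(z_\om)/2)$ have bounded overlap, and they lie in $\frac12B$ whenever $\om$ extends a suitable fixed path. The sum of $e^{S_n\Psi}$ over all finite extensions of a fixed path converges exactly when $P(\Psi)<0$. Therefore
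\begin{equation}\label{crit}
P(\Psi)<0\iff\int_{\Om\cap B}H\,dA<\infty\iff\int_{\Om\cap\frac12B}H\,dA<\infty .
\end{equation}

Take $\zeta\in C_c^\infty(B)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\frac12B$. By Lemma \ref{law} and the divergence theorem, for $y>0$,
\[
I_c(y):=\int_{\{u=y\}}\zeta G_c\,d\mathcal H^1=-\int_{\{u>y\}}\nabla\zeta\cdot V_c\,dA .
\]
Both $\log|\nabla u|$ and $\Theta$ are $O(\log(1/d))$. So for small $c$ we have $|V_c|\le Cd^{-1/2}|\nabla u|^{p-1}$. This majorant is integrable by \eqref{crit}, because $P(\Phi_p+g/2)<0$. Hence $I_c(y)$ has a limit $I_c(0)$ as $y\to0$, and $I_c(0)$ is continuous in $c$. Since $V_0=|\nabla u|^{p-2}\nabla u$, we have $I_0(0)=\int\zeta\,d\mu_p>0$. Thus $I_c(0)>0$ for small $c$.

By the coarea formula,
\[
\int_\Om\zeta\,G_c\,u^\e\,\frac{|\nabla u|}{u}\,dA=\int_0^\infty y^{\e-1}I_c(y)\,dy ,
\]
and the right side is finite exactly when $\e>0$. By \eqref{crit} with $b=1$, the pressure of $g+s(c)\eta_p+t(c)\varrho+\e\phi_p$ is negative exactly when $\e>0$. By continuity it vanishes at $\e=0$.
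\end{proof}

\begin{proof}[Proof of Theorem B]
Let $v(p)$ be the asymptotic variance of $\varrho$ under $m_p$, and let $\chi(p)=-\int g\,dm_p$. Both are real-analytic in $p$. At $c=0$ the potential in Proposition \ref{ellipse} is $\Phi_p$, and
\[
s'=0,\qquad t'=p-2,\qquad s''=-2(p-1)(p-2),\qquad t''=0 .
\]
Differentiating that identity once and twice at $c=0$ gives
\[
(p-2)\int\varrho\,dm_p=0,\qquad(p-2)^2v(p)=2(p-1)(p-2)\int\eta_p\,dm_p .
\]
We may cancel the factor $p-2$; at $p=2$ this is justified by continuity. Substituting into \eqref{dim}, we obtain
\begin{equation}\label{var}
D(p)=1+\frac{2-p}{2}\cdot\frac{v(p)}{\chi(p)} .
\end{equation}
The potential $\varrho$ has mean zero, and $\log(1/r_{\om|n})\sim n\chi(p)$ almost surely. So \eqref{rho} and the law of the iterated logarithm give $\tau(p)^2=v(p)/\chi(p)$ almost everywhere on each $\Ga_i$. A copy map changes the twisting by a bounded amount, so this holds almost everywhere on $\Ga$. This proves \eqref{formula}.

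Now suppose that $\delta=\HD(\Ga)>1$. By Bowen's formula \cite{PU}, $\delta$ is the only zero of $b\mapsto P(bg)$.

If $v(p)=0$ for some $p$, then $\varrho$ is a coboundary. Proposition \ref{ellipse} for the exponent $3$ then gives $P(g+s\eta_3)=0$ for $1<s\le2$. By analyticity this holds at $s=0$, so $\delta=1$, a contradiction. Thus $\tau(p)>0$ for all $p$, and $D'(2)=-\tau(2)^2/2<0$.

Suppose that $D(p)=\delta$. By \eqref{dim}, $m_p$ is the equilibrium state of $\delta g$. So $\Phi_p$ is cohomologous to $\delta g$, and $\eta_p$ is cohomologous to $\frac{\delta-1}{p-1}g$. Letting $c\to\infty$ in Proposition \ref{ellipse} gives $P(g+\eta_p)=0$. Hence $1+\frac{\delta-1}{p-1}=\delta$, that is, $p=2$. But $D(2)=1<\delta$.

Finally, if $\mu_p$ and $\mu_q$ are not mutually singular, then they have the same values of $D$ and of $\tau$. Since $\tau>0$, \eqref{formula} gives $p=q$.
\end{proof}

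\section{Examples}\label{ex}

In this section we check that snowflakes satisfy our hypotheses, and we prove Theorem C.

Fix $\theta\in(0,\pi/3]$. When $\theta=\pi/3$, we allow a segment to be either bent or \textbf{trisected} into three collinear thirds; compare the snowflakes of Rohde \cite{Ro}. Start from the equilateral triangle and treat every segment of every generation in an allowed way. This gives increasing polygonal domains $\Om^n$, whose boundaries converge to a curve $\Ga=\partial\Om$.

The arc $\Ga_I$ over a segment $I$ lies in the isosceles triangle on the right of $I$ with base angles $\theta/2$, because these triangles are nested. The interior angle at a vertex never changes, and it is $\pi/3$, $\pi-2\theta$, $\pi$ or $\pi+\theta$. So the triangles over adjacent segments are separated by angles of at least $\pi/3$. By induction, the triangles over nonadjacent segments of the same generation as $I$ are at distance at least $c|I|$ from each other. Ahlfors' three-point condition follows. Thus all these curves are $K$-quasicircles for one absolute constant $K$.

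A \textbf{generator} is a finite set of moves, starting with a bend, that turns a segment into a chain whose first and last segments have equal length. Applying it repeatedly to all segments of the chain gives a \textbf{self-similar snowflake}. We call the segments that occur in this iteration \textbf{tiles}.

\begin{lem}
Every self-similar snowflake is self-conformal.
\end{lem}

\begin{proof}
Let the type of a vertex be its angle together with the ratio of the lengths of the two adjacent tiles. Applying the generator does not change it. Let the type of a tile be the pair of types of its endpoints. The similarity between two tiles of the same type also matches their neighbors, so it is a copy map between their arcs.

The tiles that avoid the three initial corners have finitely many types, and their arcs cover $\Ga$ except for these corners. Each of these types occurs in every tile after two applications of the generator. Choose one arc $\Ga_i$ of each type, from the same stage of the iteration. These arcs and their subdivisions give the required primitive graph.
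\end{proof}

\begin{proof}[Proof of Theorem C(a)]
For the von Koch snowflakes the graph does not depend on $\theta$. It has four edges leaving each vertex, and $g=-\log(2+2\cos\theta)$. Let $j(\om)\in\{0,-1,1,0\}$ according to which of the four pieces $\om_1$ represents.

Let $a_I$ be the point at distance $c|I|$ to the left of the midpoint of a tile $I$. For $\xi\in\Ga_I$, the angle from $I$ to $a_I-\xi$ lies in $[c',\pi-c']$. On the segment from $a_I$ to the corresponding point of a child of $I$, the function $\arg_\xi$ changes by less than $\pi$. So for small $\theta$, \eqref{rho} gives $S_n\varrho=\theta S_nj+O(1)$. By \eqref{var},
\begin{equation}\label{flat}
D_\theta(p)=1+\frac{(2-p)\,\theta^2\,v_\theta(p)}{2\log(2+2\cos\theta)},
\end{equation}
where $v_\theta(p)$ is the asymptotic variance of $j$ under $m_{p,\theta}$.

Fix $p_0$. The constants in Sections \ref{quot}--\ref{real} can be chosen independently of $\theta$. Indeed, $K$ is absolute, and the $T_e$ are similarities, so only Lemma \ref{ratio}(a) is needed. The sets $E_j$ in Proposition \ref{pot} can then be defined for all $\theta$ at once. So the maps $p\mapsto\Phi_{p,\theta}$ are uniformly bounded and holomorphic from one disc into one space $H_\beta$.

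By Montel's theorem, every sequence $\theta\to0$ has a subsequence along which these maps converge locally uniformly in $H_{\beta'}$, where $\beta<\beta'<1$. Along it, $v_\theta$ converges in $C^1$ near $p_0$ to the variance of $j$ for the limit potential. By \eqref{flat}, the entropy $D_\theta(p)\log(2+2\cos\theta)$ of $m_{p,\theta}$ tends to $\log4$. So the limit equilibrium state is the measure of maximal entropy, for which the four pieces are independent and equally likely. Hence $v_\theta\to1/2$ in $C^1$ near $p_0$. Differentiating \eqref{flat} completes the proof.
\end{proof}

From now on $\theta=\pi/3$, and $D_*$ denotes the dimension function of the classical snowflake. By Theorem B, $D_*(p)-1$ has the sign of $2-p$. For any curve constructed above, let $u$ be its capacitary function. For a descendant $J$ of a segment $I$, put $\mu(J|I)=\mu_u(\Ga_J)/\mu_u(\Ga_I)$. Constants now depend only on $p$. By doubling,
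\begin{equation}\label{child}
c\le\mu(J|I)\le1-c\qquad\text{for each child $J$ of $I$}.
\end{equation}

\begin{lem}\label{compare}
Let $I$ have generation at most $n$, and let $\Pi$ be the part of $\partial\Om^n$ over $I$. Let $v$ be a positive solution for the domain $\Om^n$ in the $\e|I|$-neighborhood of $\Pi$. Then $\mu(J|I)\asymp\mu_v(J)/\mu_v(\Pi)$ for every side $J$ of $\Pi$, with constants depending only on $p$ and $\e$.
\end{lem}

\begin{proof}
Put $\delta=3^{-n}$ and $s_0=\e|I|/C$. For $x\in\Pi$, let $a_s=a_s(x)$ be taken in $\Om^n$. We claim that for $\delta\le s\le s_0$,
\begin{equation}\label{scale}
\Bigl|\log\frac uv(a_s)-\log\frac uv(a_{s/2})\Bigr|\le C\bigl((s/s_0)^\kappa+(\delta/s)^\kappa\bigr).
\end{equation}
If $s/\delta$ or $s_0/s$ is bounded, this is Harnack's inequality.

Otherwise put $R=\min\{s_0,\ s(s/\delta)^{\alpha/(2A)}\}$, and let $m$ be the maximum of $u$ on $\partial\Om^n\cap\overline B(x,R)$. Every point of $\partial\Om^n$ is within $\delta$ of $\Ga$. So Fact \ref{BL}(a) gives
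\[
m\le C(\delta/R)^\alpha(R/s)^Au(a_s)\le C(\delta/s)^{\alpha/2}u(a_s).
\]
Let $\tilde u$ be $p$-harmonic in $\Om^n(x,R)$ with boundary values $(u-m)^+$. Then $u-m\le\tilde u\le u$, and $\tilde u$ is a positive solution in $\Om^n(x,R/C)$. Compare each of $\tilde u$ and $v$ with the capacitary function of $\Om^n$, using Lemma \ref{ratio}(a). This shows that $\log(\tilde u/v)$ oscillates by at most $C(s/R)^\kappa$ on $\Om^n(x,s)$, and \eqref{scale} follows.

The sum of the bounds \eqref{scale} over dyadic scales is $O(1)$. By Harnack's inequality, $\log(u/v)(a_{s_0}(x))$ varies by $O(1)$ along $\Pi$. By Fact \ref{BL}(b), the ratios $\mu_u(\Ga_J)/\mu_v(J)$ are therefore comparable to one another. Summing over $J$ proves the lemma.
\end{proof}

\begin{lem}\label{run}
Suppose that for $n$ generations, starting with $I$, all descendants of $I$ are trisected, or all are bent. Put $D=1$ in the first case and $D=D_*(p)$ in the second. Then
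\[
\sum_J\mu(J|I)\,\bigl|\log\mu(J|I)+nD\log3\bigr|=o(n),
\]
where $J$ runs over the descendants of depth $n$. The error is uniform over all curves and all $I$.
\end{lem}

\begin{proof}
Let $\mu'$ be normalized length in the first case. In the second case let it be the normalized $p$-harmonic measure on one side of the classical snowflake, transferred to the descendants of $I$.

Let $I'$ be a descendant that contains no endpoint of $I$. Near $I'$, our polygon is similar to a half-plane or to a classical snowflake polygon. Apply Lemma \ref{compare} with $v$ linear in the first case. In the second case apply it to both curves, with $v$ the capacitary function of the classical polygon. We get
\begin{equation}\label{same}
\mu(J|I')\asymp\mu'(J|I').
\end{equation}

Fix a depth $k$. By \eqref{child}, the two extreme descendants of depth $k$ have total mass at most $2(1-c)^k$. Outside them, $\mu(J|I)\asymp\mu'(J)$ with constants depending on $k$. By Theorem A, $-\frac1n\log\mu'(J)\to D\log3$ in $\mu'$-probability. Also $\frac1n|\log\mu(J|I)|\le C$ by \eqref{child}. Let $n\to\infty$ and then $k\to\infty$.
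\end{proof}

\begin{proof}[Proof of Theorem C(b)]
Define a generator, depending on $L\ge4$ and $n$, as follows. Bend the segment $I$ once, and then trisect everything $L-1$ times. Let $o$ be a vertex created by the bend, and let $I^*$ be the second segment from $o$ on one side. Bend $I^*$ and all its descendants for $n$ generations.

The angle at $o$ is $\pi/3$ or $4\pi/3$, as we choose. The sector with this angle has a homogeneous positive solution of some degree $k(p)$; see \cite{Ar} and the formula for $k(p)$ in \cite{LS}. Put $\gamma(p)=2-p+(p-1)k(p)$. For the two angles, that formula gives respectively
\[
\gamma(p)=1+\tfrac25\bigl(p+\sqrt{p^2+5p-5}\bigr),\qquad
\gamma(p)=1-\tfrac1{16}\bigl(\sqrt{p^2+32p-32}-p\bigr).
\]
Both functions are positive. The first is strictly increasing and the second is strictly decreasing. Apply Lemma \ref{compare} to this solution and to the segment of depth two at $o$ that contains $I^*$. It gives
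\begin{equation}\label{q}
q:=\mu(I^*|I)\asymp3^{-L\gamma(p)} .
\end{equation}

Given a tile $I$, choose the next tile $J$ with probability $\mu(J|I)$. By \eqref{child} and Lemma \ref{run}, as $L,n\to\infty$,
\begin{align*}
\mathbb E\bigl(-\log\mu(J|I)\bigr)&=(1+o(1))\bigl(L+qnD_*(p)\bigr)\log3,\\
\mathbb E\log(|I|/|J|)&=(L+qn)\log3,
\end{align*}
uniformly in $I$. By the strong law for bounded martingale differences, the local dimension $D(p)$ lies between the infimum and the supremum over $I$ of the quotient of these expectations.

Choose $\gamma_*$ strictly between $\gamma(p_1)$ and $\gamma(p_2)$, and put $n=\lceil3^{L\gamma_*}\rceil$. By \eqref{q}, as $L\to\infty$,
\[
D(p)\to D_*(p)\ \text{ if }\gamma(p)<\gamma_*,\qquad D(p)\to1\ \text{ if }\gamma(p)>\gamma_* .
\]
If $2<p_1<p_2$, use the angle $\pi/3$. Then $D(p_1)\to D_*(p_1)<1$ and $D(p_2)\to1$. If $p_1<p_2<2$, use the angle $4\pi/3$. Then $D(p_1)\to1$ and $D(p_2)\to D_*(p_2)>1$. In both cases $D(p_1)<D(p_2)$ for large $L$.
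\end{proof}

\begin{proof}[Proof of Theorem C(c)]
Use the angle $\pi/3$, and put $L_k=4+\lceil\log k/(\gamma(p_0)\log3)\rceil$. At stage $k$, apply the preceding rule with $L=L_k$ to every active segment. The segment $I^*$ is now bent forever, and the other segments of depth $L_k$ stay active. By \eqref{q}, the conditional probability of entering a segment $I^*$ at stage $k$ is comparable to $k^{-\gamma(p)/\gamma(p_0)}$.

If $p\le p_0$, the sum of these probabilities diverges, so almost every point lies on some arc $\Ga_{I^*}$. By \eqref{same}, the local dimension on these arcs is $D_*(p)$ almost everywhere. Hence $\HD(\mu_p)=D_*(p)$.

If $p>p_0$, the sum converges, so the set $E$ of points that stay active forever has positive measure. At stage $k$, the increment of $-\log\mu_u$ down to depth $L_k$ is $O(L_k)=O(\log k)$. By Lemma \ref{run}, its conditional mean is $(1+o(1))L_k\log3$. The strong law for martingales shows that the local dimension is $1$ almost everywhere on $E$. Off $E$ it is $D_*(p)<1$ almost everywhere. So $\HD(\mu_p)=1$.

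Since $D_*(p_0)<1$, the dimension jumps at $p_0$.
\end{proof}

\end{document}
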